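\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,mathpazo}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pos}{pos}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\title{On primitive $\omega$-categorical structures\\ with exponentially many finite substructures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the closed primitive oligomorphic groups with at most exponentially many orbits on $n$-sets. Besides the five highly homogeneous groups, there are two groups for each finite cover of the circle, and there are groups of dense trees built from prescribed local actions. We compute the growth constant of each group. The constants begin $1,\ 2,\ 2.48,\ 3,\ 3.31,\ 3.50$ and first accumulate at $3.5608\ldots$, the growth constant of series-parallel networks. Only finitely many groups lie below any smaller bound.
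\end{abstract}

\section{Introduction}

Let $G$ be an oligomorphic group of permutations of a countably infinite set $M$, and write $f_n$ for its number of orbits on $n$-element subsets. We take $G$ closed, so that it is the automorphism group of an $\omega$-categorical structure on $M$, and call
\[\gamma(G)=\liminf f_n^{1/n}\]
its \emph{growth constant}. Cameron \cite{Cam76} showed that $f_n$ is identically $1$ only for the five reducts of $(\Q,<)$. Macpherson \cite{Mac} proved that every other primitive group has $\gamma\geq 2^{1/5}$, and conjectured that the right bound is $2$. After an improvement by Merola \cite{Mer}, Simon \cite{Sim} proved the conjecture except for strictly stable structures, and Braunfeld \cite{Br} settled that case.

\begin{thm}[Simon, Braunfeld]\label{th:old}
If $G$ is primitive and does not come from a reduct of $(\Q,<)$, then $f_n\geq 2^n/p(n)$ for some polynomial $p$.
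\end{thm}

Bodor \cite{Bod} has since classified all the groups, primitive or not, which fall below this bound. As for what lies above it, Simon suggests that the local order and one of its reducts are the only primitive structures with $\gamma=2$, and that the next constant is about $2.483$. Braunfeld \cite{Br} asks for a classification in the whole exponential range, together with the spectrum of growth rates. We give such a classification for primitive structures. The groups in the statement are defined in Section~\ref{sec:groups}.

\begin{thm}\label{th:main}
Let $G$ be a closed primitive oligomorphic group with $\gamma(G)<\infty$. Up to isomorphism of permutation groups, $G$ is one of the following:
\begin{enumerate}
\item the group of one of the five reducts of $(\Q,<)$, with $\gamma=1$;
\item one of the two groups $C_k$, $C_k^{\pm}$ of the $k$-fold cover of the circle, $k\geq2$, with $\gamma=k$;
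\item the group $K(\D)$ of a tree datum $\D$ whose local groups have at most exponential growth. In this case $1/\gamma$ is the radius of convergence of the series defined by equation~\eqref{eq:T}.
\end{enumerate}
Conversely, all these groups have at most exponential growth. Those in (1) and (2) are primitive, and Proposition~\ref{prop:count} says which of those in (3) are.
\end{thm}

For a $2$-transitive group $L$, finite or oligomorphic, let $\gamma_L$ be the exponential growth rate, in the number of leaves, of rooted trees in which each inner vertex has at least two children, placed on the domain of $L$ up to the action of $L$. Write $\gamma_m$ for $\gamma_{\Sym(m)}$. The values $\gamma_2=2.4832\ldots$ and $\gamma_\infty=3.5608\ldots$ are classical \cite{Cam87,RS}. Numerically, $\gamma_3\approx3.31$ and $\gamma_4\approx 3.50$.

\begin{thm}\label{th:spectrum}
Consider closed primitive oligomorphic groups, up to isomorphism of permutation groups.
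\begin{enumerate}
\item Their growth constants below $4$ are exactly $1,2,3$ and those $\gamma_L$ which are less than $4$.
\item For each $c<\gamma_\infty$, only finitely many of them have $\gamma\leq c$. The sequence $(\gamma_m)$ increases strictly to $\gamma_\infty$, which is therefore the least accumulation point of the growth constants.
\item The first six constants are $1<2<\gamma_2<3<\gamma_3<\gamma_4$, and each one after the first belongs to exactly two groups. These are $C_k$ and $C_k^\pm$ for the constant $k$, and the groups of the $C$- and $D$-relations of valency $m+1$ for the constant $\gamma_m$.
\end{enumerate}
\end{thm}

This contains Theorem~\ref{th:old}, since $f_n(C_2^\pm)\geq 2^{n-2}/n$, and confirms Simon's two predictions. Note that Theorem~\ref{th:main} takes the local groups as parameters. Any group of at most exponential growth can occur as one, and we do not classify the imprimitive ones.

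The strategy of producing linear orders and gluing them is Simon's \cite{Sim,SimR}. Our orders are allowed to have infinite fibres, and this is where trees come from. The orders are obtained from the work of Braunfeld and Laskowski on monadic NIP \cite{BL}, and are a definable version of Shelah's linear decompositions \cite{Sh}. Chernikov \cite{Che} obtains semilinear orders in the same setting from forking. Treelike examples go back to Cameron \cite{Cam87}; see also \cite{AN}. The groups $K(\D)$ generalise the kaleidoscopic groups of Duchesne, Monod and Wesolek \cite{DMW}, themselves modelled on the groups of Burger and Mozes \cite{BM}. Crossing components are borrowed from the decomposition theory of Cunningham and Edmonds \cite{CE}. Beyond standard material, we use only the facts stated in Section~\ref{sec:nip}.

\section{Preliminaries}

Throughout, $M$ is countably infinite and $\omega$-categorical, and $G=\aut(M)$. \emph{Definable} allows parameters, $\acl$ is taken in $M^{eq}$, and a definable set is identified with its canonical parameter. For an imaginary $e$, let $G_e$ be its stabiliser and $G_e^\circ$ the pointwise stabiliser of $\acl(e)$; put $G^\circ=G_\emptyset^\circ$.

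We recall some standard facts. The group $G_e^\circ$ has finitely many orbits on each sort, namely the types over $\acl(e)$. It fixes nothing outside $\acl(e)$ and has no proper open subgroup of finite index, and $G_e/G_e^\circ$ is profinite. Every open subgroup of $G$ is of the form $G_e$. If $G$ is primitive, then $G^\circ$ is transitive and $\acl(x)\cap M=\{x\}$ for $x\in M$.

\begin{lemma}\label{lem:words}
Let $c$ be a finite tuple. If for every $m$ the group $G_c$ has at least $k^m$ orbits on sets of size $nm$, then $k\leq\gamma(G)^n$.
\end{lemma}
\begin{proof}
The sequence $(f_N)$ is non-decreasing \cite[Chapter 3]{Cam90}. Adjoining $c$, of length $l$, to a set gives $k^m\leq 2^l(nm+l)^lf_{nm+l}$, and the result follows.
\end{proof}

\subsection{Circles, trees and their groups}\label{sec:groups}

Colour $\Q$ by $\Z/k\Z$ so that every colour is dense and $x\mapsto x+1$ adds $1$ to the colour. Let $C_k$ be the group induced on $\Q/\Z$ by the increasing colour-preserving bijections that commute with $x\mapsto x+1$. Let $C_k^\pm$ be induced by the monotone bijections $g$ that permute the colour classes and satisfy $g(x+1)=g(x)\pm1$. It contains $C_k$ with index $2$.

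For $k=1$ we get two of the reducts of $(\Q,<)$, and $C_2$ is the group of the local order. All these groups are primitive: a nontrivial congruence contains the pairs of the same colour in any arc, and going round the circle then connects all colours. Reading colours from a chosen point of a finite set gives
\[k^{n-1}/2n\leq f_n(C_k^\pm)\leq f_n(C_k)\leq k^{n-1}.\]

A \emph{tree} is a set $V$ with a betweenness relation, such that each finite subset lies in a finite subset on which betweenness is that of a graph-theoretic tree. So we have segments, medians, convex sets and the Helly property. The tree is \emph{dense} if segments with distinct ends are infinite. The \emph{branches} with \emph{base} $v$ are the maximal convex subsets of $V\setminus\{v\}$. A vertex with one branch is a \emph{leaf}, and the other vertices are \emph{inner}. We use two kinds of trees.
\begin{itemize}
\item In a \emph{rooted} tree, betweenness comes from a semilinear order with meets and no least element. The \emph{cones} are the branches lying above their base. The \emph{arcs} are the segments $[u,v]$ with $u<v$, and they are always oriented upwards.
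\item In an \emph{unrooted} tree, the cones are all the branches at inner vertices. The arcs are all the segments with distinct ends, and they may be oriented either way.
\end{itemize}

Let $F$ be a group and $\sgn:F\to\{\pm1\}$ a homomorphism, trivial in the rooted case and onto in the unrooted case. A \emph{framing} of a dense tree assigns to each arc $s$ an $F$-torsor $P(s)$ of \emph{frames}, with compatible isomorphisms $P(s')\cong P(s)$ for $s'\subseteq s$, called \emph{transport}. Each frame orients its arc, compatibly with transport, and $\varphi f$ has the same orientation as $\varphi$ if and only if $\sgn f=1$.

The \emph{star} of a vertex $v$ consists of the set $\Omega$ of its branches, the torsor $P_\alpha$ of frames of an arc from $v$ into $\alpha$ for each $\alpha\in\Omega$, the division of these frames into \emph{incoming} and \emph{outgoing} ones, and the transports $\tau_{\alpha\beta}:P_\alpha\to P_\beta$ along arcs through $v$. An \emph{abstract star} is any such system with $\Omega$ nonempty and countable. Thus $\tau_{\alpha\beta}=\tau_{\beta\alpha}^{-1}$ is an isomorphism of torsors exchanging incoming and outgoing frames. In the unrooted case it is defined for all $\alpha\neq\beta$. In the rooted case exactly one branch has incoming frames, and $\tau_{\alpha\beta}$ is defined when that branch is $\alpha$ or $\beta$.

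\begin{defi}
A \emph{tree datum} $\D$ consists of $(F,\sgn)$, abstract stars $\Sigma_0,\ldots,\Sigma_r$ and groups $H_i\leq\aut(\Sigma_i)$. We require that $H_i$ have finitely many orbits on $\{\text{frames of }\Sigma_i\}\times\Omega_i^n$ for every $n$, that $|\Omega_i|\geq3$ for all $i\geq1$, and that $|\Omega_i|\geq 3$ for at least one $i\geq 0$.

For each $i$ and each $H_i$-orbit of incoming frames, choose a representative $p\in P_\alpha$. Its stabiliser, acting on $\Omega_i\setminus\{\alpha\}$, is a \emph{local group}. Let $\LL$ be the finite list of local groups, and $\LL_0$ the part coming from $i=0$.
\end{defi}

A \emph{$\D$-tree} is a countable dense framed tree in which each vertex has a \emph{type} $i$ and an $H_i$-orbit of isomorphisms, called \emph{charts}, from $\Sigma_i$ to its star. It is \emph{generic} if the following hold for each $i$ and each incoming frame $p\in P_\alpha$ of $\Sigma_i$.
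\begin{enumerate}[(G1)]
\item Given $\beta\in\Omega_i\setminus\{\alpha\}$ and a frame $\varphi$ of an arc $s$, some vertex interior to $s$ has a chart sending $p$ to $\varphi$ and $\beta$ to the branch in which $s$ continues.
\item Given a branch $A$ and an outgoing frame $\varphi$ of $A$, some vertex of $A$ has a chart sending $p$ to the transport of $\varphi$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
There is a unique generic $\D$-tree up to isomorphism. Consider finite subsets closed under medians (meets, in the rooted case). A tree isomorphism between two of them, together with isomorphisms of stars respecting charts, branches and transport, extends to an automorphism.
\end{lemma}
\begin{proof}
Build the tree from finite ones, in which each edge identifies two torsors, by attaching vertices in unused branches and by subdividing edges. In a subdivision one of the two new identifications is chosen freely, and the other is forced by transport. Up to the actions of $F$ and the $H_i$ there are countably many requirements, so we can meet all of them and fill every branch. The rest is back-and-forth. A new vertex that keeps a finite set closed lies on an edge or in an unused branch, and (G1) or (G2) provides its image together with a chart.
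\end{proof}

We define $K(\D)$ as the closure of the group induced by the automorphisms of the generic $\D$-tree on the vertices of type $0$. It is transitive and oligomorphic by the lemma.

If $\sgn$ is injective, frames carry no information. An unrooted datum with a single star then gives a kaleidoscopic group \cite{DMW}. If instead $\Sigma_0$ is a leaf, $r=1$ and $H_1$ is the full automorphism group of a star with $m+1$ branches, we get the $C$-relation (rooted) or $D$-relation (unrooted) of valency $m+1$. For an example with nontrivial frames, take $F=\Z/4\Z$ and a leaf $\Sigma_0$ with $H_0=1$. Let $\Omega_1=\Z/3\Z$, $P_\alpha=F$ and $\tau_{\alpha,\alpha+1}(j)=j+1$, and let $H_1$ be generated by $\alpha\mapsto\alpha+1$ and $j\mapsto j+2$. The leaves in a cone then fall into two classes, which are exchanged by going once round a vertex.

Let $L$ be a permutation group and $T(x)$ the generating series of a set of objects by size. Write $W_L(T)$ for the series counting, by total size, the $L$-orbits of finitely supported partial maps from the domain of $L$ to that set. Let $W_L^{\geq2}(T)$ count those with at least two points in the support. For instance, $W^{\geq2}_{\Sym(2)}(T)=(T(x)^2+T(x^2))/2$. We attach to $\D$ the series $T=\sum_{n\geq1}t_nx^n$ defined recursively by
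\begin{equation}\label{eq:T}
T=\sum_{L\in\LL}W_L^{\geq2}(T)+x\sum_{L\in\LL_0}W_L(T).
\end{equation}

\subsection{Stability and monadic NIP}\label{sec:nip}

\begin{fact}[{\cite[Theorems 1.1 and 1.2, with the corrigenda]{BL}}]\label{fact:BL}
If $\gamma(G)<\infty$, then $M$ is monadically NIP, and the following hold in a monster model.
\begin{enumerate}
\item (dp-minimality) Given two mutually indiscernible sequences and an element $x$, one of the sequences is indiscernible over $x$.
\item If an indiscernible sequence with no first or last term is indiscernible over each element of a set $B$, then it is indiscernible over $B$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorem 1.1]{Br}} and \cite{Mac}]\label{fact:stable}
If $M$ is stable and primitive and $\gamma(G)<\infty$, then $M$ is a pure set.
\end{fact}

\begin{fact}[Shelah; see {\cite[Theorem 2.67]{SimG}}]\label{fact:order}
An unstable NIP structure carries a definable quasi-order on its elements with an infinite chain.
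\end{fact}

\subsection{Factors and lines}

A definable set $A\subseteq M$ is a \emph{factor} if, for each $n$, the $n$-tuples from $A$ realise finitely many types over $M\setminus A$. It is \emph{nontrivial} if it is infinite and coinfinite.

Only finitely many equivalence relations on $A^n$ are definable over the canonical parameter of $A$. So $A$ is a factor if and only if every definable relation between tuples from $A$ and tuples from $M\setminus A$ is a finite union of rectangles. In particular, complements of factors are factors. If a factor $A$ and such a relation are definable over $\acl(e)$, then so are the maximal rectangles. Hence for $g\in G_e^\circ$, the map equal to $g$ on $A$ and to the identity elsewhere lies in $G_e^\circ$. Applying this twice shows that factors form a Boolean algebra. We also get
\[G_A^\circ=R(A)\times R(M\setminus A),\]
where $R(A)$ is the subgroup of $G_A^\circ$ fixing $M\setminus A$ pointwise. The group $R(A)$ has no proper open subgroup of finite index, so it fixes every imaginary on which it has a finite orbit. Consequently $R(A)\leq R(B)$ for factors $A\subseteq B$.

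\begin{lemma}\label{lem:limit}
Let $\FF$ be a union of finitely many $G$-orbits of factors, and let $W$ be definable. If every finite subset of $W$ lies in a member of $\FF$ contained in $W$, then $W$ is a factor.
\end{lemma}
\begin{proof}
Tuples with distinct types over $M\setminus W$ have distinct types over the complement of such a member, and the number of those types is uniformly bounded.
\end{proof}

An imaginary $e$ is \emph{point-like} if, for every factor $Z$, one of $R(Z)$ and $R(M\setminus Z)$ fixes $e$. In that case every element of $\acl(e)$ is point-like.

Let $X\subseteq M$ be a definable set with a definable linear quasi-order, whose quotient $\Lambda$ is dense without endpoints. We write $X_t$ for the \emph{fibre} over $t\in\Lambda$, and $X_J$ for the preimage of $J\subseteq\Lambda$.

\begin{defi}
$X$ is a \emph{line} if for all $s<t$ in $\Lambda$, with $J=(s,t)$:
\begin{enumerate}[(L1)]
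\item $X_J$ is a factor;
\item $X_J$ and its order are definable with parameters from $X\setminus X_J$;
\item every orbit of $R(X_J)$ on $J$ is dense in $J$.
\end{enumerate}
\end{defi}

By (L2), an automorphism fixing $M\setminus X_J$ pointwise preserves $X$ and its order, so (L3) makes sense. By (L3), the parameters in (L2) can be taken from $X_{(s',s]}\cup X_{[t,t')}$ for any $s'<s$ and $t'>t$. Fibres are factors by (L1). The next theorem is proved in Section~\ref{sec:line}.

\begin{thm}\label{th:line}
If $M$ is unstable and $\gamma(G)<\infty$, then $M$ contains a line.
\end{thm}

\section{Tameness of lines}

In this section $X$ and $Y$ are lines, and intervals are bounded. Each statement has a mirror image, obtained by reversing orders.

\begin{lemma}\label{lem:omin}
Every definable proper nonempty initial segment of $\Lambda$ has a supremum. If $Z$ is a factor and $t\in\Lambda$, then for some $u>t$ the set $X_{(t,u)}$ is contained in $Z$ or disjoint from $Z$.
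\end{lemma}
\begin{proof}
If $J$ is open and $X_J$ contains no parameter of a given definable set, then $R(X_J)$ preserves that set. With (L3), this gives the first statement. For the second, take such a $J=(t,u)$. If $Z$ and its complement both meet $X_J$, then both have dense image in $J$, and the order between them is not a finite union of rectangles.
\end{proof}

Thus the factors containing some $X_{(t,u)}$ form a non-principal ultrafilter in the algebra of factors. We call it the \emph{right germ} of $X$ at $t$.

\begin{lemma}\label{lem:germ}
If the right germs of $X$ at $t$ and of $Y$ at $t'$ are equal, then some $X_{(t,u)}$ and $Y_{(t',u')}$ are equal as ordered sets.
\end{lemma}
\begin{proof}
Choose $X_{(t,u_1)}\subseteq Y_{(t',v)}\subseteq X_{(t,u_0)}$. Let $z<_Yx$ lie in $Y_{(t',v)}$. The group $R(Y_{(t',x)})$ fixes $x$ and preserves the order of $X$. By (L3) it moves $z$ into $X_{(t,x)}$, as this set belongs to the common germ. So $z<_Xx$. Symmetrically, $z<_Xx$ implies $z<_Yx$ on $X_{(t,u_1)}$. Hence $X_{(t,x)}=Y_{(t',x)}$, with the same order, for $x\in X_{(t,u_1)}$.
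\end{proof}

\begin{lemma}\label{lem:fibre}
Suppose that the left and right germs of $Y$ at $t$ are the left germ of $X$ at $t_1$ and the right germ of $X$ at $t_2\geq t_1$. Then $t_1=t_2$ and $Y_t=X_{t_1}$. In particular, a fibre is determined by its two germs.
\end{lemma}
\begin{proof}
Choose $s<t_1$ and $u>t_2$ inside the common pieces given by Lemma~\ref{lem:germ}. Both $X_{(s,u)}$ and $Y_{(s,u)}$ are definable, with their orders, over points of the common pieces outside $(s,u)$. So each of $R(X_{(s,u)})$ and $R(Y_{(s,u)})$ preserves both ordered sets. The first group moves any $X_r$ with $t_1\leq r\leq t_2$ onto a fibre in a common piece. Therefore $X_r$ is a fibre of $Y_{(s,u)}$, and it can only be $Y_t$.
\end{proof}

\begin{lemma}\label{lem:fork}
Suppose that $X$ at $t$ and $Y$ at $t'$ have the same right germ and different left germs. Then $X_{<t}\subseteq Y_{t'}$.
\end{lemma}
\begin{proof}
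We first show that $X_t$ belongs to the left germ of $Y$. Otherwise, since this germ is neither germ of $X$ at $t$, there is an open $J\ni t$ with $X_J$ disjoint from some $Y_{(s,t')}$. Take $g\in R(X_J)$ moving $t$ to the right, within the common piece. At $gt'$, the line $gY$ has the left germ of $Y$ at $t'$ and the right germ of $Y$ at a later point. This contradicts Lemma~\ref{lem:fibre}.

By symmetry, $Y_{t'}$ contains some $X_{(s,t)}$. For any $r<t$, the group $R(X_{(r,t)})$ fixes $X_{\geq t}$ pointwise, hence fixes both germs of $Y$ at $t'$, hence preserves $Y_{t'}$. It moves any given point of $X_{(r,t)}$ into $X_{(s,t)}$, and the result follows.
\end{proof}

\begin{prop}\label{prop:pointlike}
If a line has an infinite fibre, then there is a nontrivial point-like factor.
\end{prop}
\begin{proof}
Let $X_t$ be infinite. The stabiliser of the right germ at $t$ is open, so it is $G_e$ for some $e$. Of two complementary factors, one belongs to the germ, and a group fixing that one pointwise fixes the germ. So $e$ is point-like.

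Let $O$ be the $G_e$-orbit of the left germ at $t$. By Lemma~\ref{lem:fibre}, each $\mathfrak v\in O$ determines a conjugate $A_{\mathfrak v}$ of $X_t$. If $O$ is finite, then $X_t\in\acl(e)$ and we are done. Assume it is infinite, and let $W=\bigcup_{\mathfrak v\in O} A_{\mathfrak v}$.

\medskip
\underline{Claim}: Each $x\in W$ lies in $A_{\mathfrak v}$ for all but at most one $\mathfrak v$.

\emph{Proof}: Let $X^1,X^2,X^3$ be $G_e$-conjugates of $X$ with distinct left germs and with fibres $A_1,A_2,A_3$. They have a common piece on the right, which we index by $(t,u)$. Suppose that $x\in A_1\setminus A_2$. Choose an open $J\ni t$ with $x\notin X^2_J$, and $g\in R(X^2_J)$ with $t'=gt\in(t,u)$. At $t'$, the lines $gX^3$ and $X^1$ have the same right germ and different left germs. By Lemma~\ref{lem:fork}, $gA_3\supseteq X^1_{<t'}\ni x$. Since $gx=x$, we get $x\in A_3$, which proves the claim.

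\medskip
By Lemma~\ref{lem:limit}, $W$ is a factor. It is infinite and definable over $e$. The common piece of two of the lines misses both of their fibres, so by the claim it misses $W$. Thus $W$ is coinfinite.
\end{proof}

\section{Gluing lines}

From now until the end of this section, $M$ is primitive.

\subsection{Finite fibres}

\begin{prop}\label{prop:circle}
If $M$ has a line with only finite fibres, then $M$ is a reduct of $(\Q,<)$, or $G$ is $C_k$ or $C_k^\pm$ for some $k$.
\end{prop}
\begin{proof}
We use only the conjugates of this line and their reverses. Let $x\in X_t\cap Y_{t'}$. If the two lines share no germ there, then for a small open $J\ni t$ the group $R(X_J)$ fixes both germs of $Y$. It then preserves the finite set $Y_{t'}$, although $x$ has an infinite orbit. So one germ is shared. By Lemma~\ref{lem:fork} so is the other, and $X_t=Y_{t'}$. The fibres therefore form an invariant partition of $M$, and they are singletons.

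Two closed intervals of lines which leave a point with the same germ are nested. Indeed, their largest common initial segment has a supremum in each, by Lemma~\ref{lem:omin}. The two suprema have the same left germ, so they are equal and have the same right germ. By Lemma~\ref{lem:germ}, one of the intervals ends there.

Call a finite concatenation of closed intervals a \emph{path} if it does not turn back at any junction. Of two paths with the same initial point and germ, one extends the other. So the paths from a base point form a dense linear order $\tilde M$. The endpoint map $\delta:\tilde M\to M$ is a local isomorphism, and is onto by primitivity. Every element of $G$ lifts to a monotone bijection of $\tilde M$. If $\delta(a)=\delta(b)$, there is a monotone bijection $h$ with $\delta h=\delta$ and $ha=b$. It is increasing, since otherwise $\delta$ would not be injective near its fixed cut. Each fibre of $\delta$ is finite on bounded intervals. So these maps form a group which is trivial, or is generated by a map $d$ with unbounded orbits.

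Call the orbits of $R(X_J)$ on $X_J$ the \emph{colours} of $J$. For $J\subseteq J'$, the natural map from colours of $J$ to colours of $J'$ is onto by (L3). Also by (L3), $J$ contains a conjugate of $J'$, so the two intervals have the same number of colours and the map is bijective. The colours thus patch to a partition of $\tilde M$ into $k$ dense sets, permuted by the lifts of $G$. By primitivity, $d$ permutes them in a single cycle, and $k=1$ if there is no $d$.

Suppose that $d$ exists. Then $(\tilde M,d)$ is the coloured order of Section~\ref{sec:groups}, so $G\leq C_k^\pm$. Products of elements of the groups $R(X_J)$ move a point to any other of the same colour. They can do so while fixing a given finite set, if no lift of that set separates the two points. By induction on the length of tuples, these products are dense in $C_k$. Hence $C_k\leq G$. If there is no $d$, the same argument gives $\aut(\Q,<)\leq G$.
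\end{proof}

\subsection{Infinite fibres}

For the rest of the section, assume that there is a nontrivial point-like factor. Two subsets of $M$ \emph{cross} if all four of the corners they determine are nonempty. We identify a set with its complement when speaking of \emph{cuts}.

\begin{lemma}\label{lem:cross}
There is a nontrivial factor $A$ such that the crossing graph on the $G$-conjugates of the cut $A$ is disconnected.
\end{lemma}
\begin{proof}
Let $e$ be a nontrivial point-like factor. For $f\in\acl(e)$, the set $G_f^\circ e$ is a union of $G_e^\circ$-orbits, so there are finitely many possibilities for it. If $f'\in\acl(f)$ and $G_{f'}^\circ e=G_f^\circ e$, then $G_{f'}^\circ\subseteq G_eG_f^\circ$, and so $f\in\acl(f')$. Hence among the nontrivial factors in $\acl(e)$ there is one, $A$, with $\acl(A)$ minimal. Let $\FF$ consist of its conjugates and their complements, and put $\kappa(Z)=\acl(Z)\cap M$, a finite set.

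\medskip
\underline{Claim}: $|\kappa(A)|\leq1$.

\emph{Proof}: Otherwise, join two points when they lie in a common $\kappa(Z)$, $Z\in\FF$. This graph is connected by primitivity, and has finite diameter by $\omega$-categoricity. Put $Z^*=Z\setminus\kappa(Z)$. The group $R(Z)$ moves every point of $Z^*$, and edges are point-like, so no edge joins $Z^*$ to $(M\setminus Z)^*$.

Given $Z_i\in\FF$, pick $z\in Z_i^*$. As $\acl(z)\cap M=\{z\}$, Neumann's lemma gives $Z\in\FF$ with $z\in\kappa(Z)$ and $\kappa(Z)\cap\kappa(Z_i)=\emptyset$. The clique $\kappa(Z)$ lies in $Z_i^*$. The clique $\kappa(Z_i)$ lies on one side of $Z$; let $Z_{i+1}$ be the other side. Each point of $Z_{i+1}$ is joined to $\kappa(Z_{i+1})$ by a path inside $Z_{i+1}\cup\kappa(Z_{i+1})$, which avoids $\kappa(Z_i)$. So $Z_{i+1}\cup\kappa(Z_{i+1})\subseteq Z_i^*$. A path from $(M\setminus Z_0)^*$ to $Z_m^*$ now has to meet the disjoint sets $\kappa(Z_0),\ldots,\kappa(Z_m)$. For large $m$ this contradicts finite diameter, and the claim is proved.

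\medskip
Let $Y,Z\in\FF$ cross. They are point-like, so after taking complements we may assume that $R(Y)$ fixes $Z$ and $R(Z)$ fixes $Y$. The nonempty factor $C=Y\cap Z$ is then fixed by $G_Y^\circ$ and by $G_Z^\circ$. If $C$ is infinite, minimality gives $\acl(Y)=\acl(C)=\acl(Z)$. If it is finite, the claim gives $\kappa(Y)=C=\kappa(Z)$. So $\kappa$ is constant on components, and so is $\acl$ if $\kappa(A)=\emptyset$. When $\kappa(A)\neq\emptyset$, the function $\kappa$ is not constant on $\FF$, by transitivity. The function $\acl$ is never constant on $\FF$, because $G^\circ$ is transitive and so $A\notin\acl(\emptyset)$.
\end{proof}

\begin{prop}\label{prop:tree}
There is a dense tree $V\supseteq M$, interpretable in $M$ without parameters, such that:
\begin{enumerate}[(T1)]
\item every vertex is the median of three points of $M$;
\item a $G$-invariant equivalence relation on $V$ with convex classes is equality or has a class containing all inner vertices;
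\item every branch meets every $G^\circ$-orbit on $V$;
\item every branch meets $M$ in a factor.
\end{enumerate}
\end{prop}
\begin{proof}
Keep the family $\FF$ above. The \emph{atoms} of a crossing component $\KK$ are the classes of points not separated by any cut of $\KK$.

Let $B\in\FF$ lie outside $\KK$. Each cut of $\KK$ has a side inside one side of $B$. For two crossing cuts this is the same side of $B$. So the other side of $B$ lies in one atom of $\KK$. If $B$ ranges over a second component $\KK'$, this atom $a$ is always the same, because sides of crossing cuts intersect. Then no cut of $\KK'$ splits $M\setminus a$, so $a\cup b=M$ for an atom $b$ of $\KK'$. It follows that the family $\CC$ of all atoms of all components, with their complements, is cross-free. Note that $a$ is infinite and coinfinite, and that $\CC$ separates points by primitivity.

Embed $M$ in $2^{\CC}$, and let $V_0$ be the set of coordinatewise medians of triples from $M$. By Buneman's theorem \cite{Bun} that a finite cross-free family comes from a finite tree, $V_0$ is a tree. The members of $\CC$ are traces of convex sets with convex complements, which separate its vertices. No vertex is fixed by $G$: its branches would partition $M$, necessarily into singletons, and $a$ could not exist. Take a maximal invariant equivalence relation with convex classes whose quotient still has no fixed vertex, and let $V$ be that quotient. By primitivity, $M$ embeds in $V$. Property (T1) is inherited from $V_0$.

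Let $C$ be a nonempty, proper, invariant convex subset of $V$. It misses $M$, and the components of $V\setminus C$ partition $M$ into more than one class, hence into singletons. By (T1) each component is then a single leaf. So every nonempty invariant convex set contains all inner vertices. With maximality, this gives (T2).

Apply (T2) to the relation ``$[u,v]$ is finite''. If it is not equality, the inner vertices form a graph-theoretic tree of bounded diameter. Then $G$ fixes a vertex, which is excluded, or an edge, which divides $M$ into two blocks. Hence $V$ is dense.

Let $C$ be the convex hull of a $G^\circ$-orbit. Its finitely many $G$-conjugates intersect pairwise. Otherwise, the component of $V\setminus C$ containing a disjoint conjugate would cut out a proper nonempty $G^\circ$-invariant subset of $M$. By the Helly property their intersection is nonempty, so $C$ contains all inner vertices. Branches contain inner vertices and have convex complements, so (T3) follows.

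Finally, let $S$ be a finite subset of $B\cap M$ for a branch $B$. Infinitely many vertices lie between the base of $B$ and the hull of $S$. Lift them to a segment of $V_0$ running from $M\setminus B$ to $S$, and separate the lifts. This gives an infinite chain of members of $\CC$ between $S$ and $B\cap M$. Each component contributes at most two members to a chain. So we find $a_1\subsetneq a_2\subsetneq a_3$ in it, with only $a_2$ coming from a certain component $\KK$. One side of $a_1$ lies in an atom of $\KK$, and it is not $M\setminus a_1$, which $a_2$ splits. Likewise $M\setminus a_3$ lies in an atom. These two atoms are distinct, so $a_1\subseteq Z\subseteq a_3$ for some $Z\in\FF$. Lemma~\ref{lem:limit} gives (T4).
\end{proof}

If no vertex has three branches, then $V=M$ is a linear order up to reversal. In this \emph{linear case} we root $V$ by one of the two orders, and replace $G$ by the subgroup preserving it. Property (T2) persists: the convex congruences of a transitive group of a linear order form a chain, so each equals its conjugate under a reversal.

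\begin{lemma}\label{lem:cones}
$V$ is a rooted or unrooted tree, in a $G$-invariant way, so that every cone contains a $G^\circ$-conjugate of every cone.
\end{lemma}
\begin{proof}
The linear case is clear. Otherwise, call a branch at an inner vertex \emph{small} if it is disjoint from one of its $G^\circ$-conjugates, and \emph{large} if not.

Let $A$ be small and let $B$ be any branch. By (T3), some $gA$ with $g\in G^\circ$ has its base in $B$. Then $gA$ or its complement lies in $B$, and either way $B$ contains a conjugate of $A$. If all branches at inner vertices are small, we take $V$ unrooted.

Suppose that $A$ is large. Take a vertex with three branches, and a $G^\circ$-conjugate of $A$ based in each. At most one of these conjugates misses the vertex, so two have disjoint complements. Hence every branch at an inner vertex that is disjoint from $A$ is small, and any two large branches intersect. The intersection of all large branches is convex, invariant and misses an inner vertex, so it is empty. Every inner vertex thus lies outside some large branch, and so has exactly one large branch of its own.

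Two small branches that meet are nested, since otherwise the large branches at their bases would be disjoint. By (T3) the small branches cover $V$. By (T2), any two vertices then lie in a common small branch. So putting $u<v$ when $v$ lies in a small branch at $u$ makes $V$ rooted, with the small branches as cones.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $s,s'$ be oriented arcs, $s$ having inner ends. Some element of $G^\circ$ maps $s$ into the interior of $s'$, respecting orientations.
\end{lemma}
\begin{proof}
An oriented arc with inner ends starts into a cone, and there is a cone strictly beyond its end. By Lemma~\ref{lem:cones}, any finite list of such arcs can therefore be moved by $G^\circ$ to lie disjointly along one arc, all pointing forwards.

The $G$-conjugates of $s$, and of its reverse in the unrooted case, form finitely many $G^\circ$-orbits. Choose an arc $q$ with inner ends carrying, forwards, a member of each. Every $G$-conjugate of $q$ has the same property, in each allowed orientation.

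Put $u\equiv v$ if $[u,v]$ does not contain arbitrarily many disjoint conjugates of $q$. This is an invariant equivalence relation with convex classes. By $\omega$-categoricity, the number of such conjugates is bounded uniformly over equivalent pairs. So by the first paragraph no class contains all inner vertices. By (T2) the relation is equality, and the interior of $s'$ contains a conjugate of $q$.
\end{proof}

For a cone $A$, write $R(A)$ for $R(A\cap M)$. Let $c_n(A)$ be the finite set of its orbits on $(A\cap M)^n$, and let $c(A)=\bigsqcup_nc_n(A)$.

\begin{lemma}\label{lem:colours}
For cones $B\subseteq A$, the natural map $c(B)\to c(A)$ is bijective.
\end{lemma}
\begin{proof}
Fix $n$. Let $k$ be the least size of the image of $c_n(B)\to c_n(A)$ over all pairs $B\subsetneq A$, attained by $B_0\subsetneq A_0$. For any $B\subsetneq A$, apply Lemma~\ref{lem:dense} to an arc from the base of $A_0$ into $B_0$. This gives $g$ with $B\subseteq gB_0\subseteq gA_0\subseteq A$. So all these images have size exactly $k$. By density, representatives of all of $c_n(A)$ lie in one proper subcone. Hence $|c_n(A)|=k$ for every $A$, and the maps are bijective.
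\end{proof}

In the linear case the cones form a chain, so the sets $c_1(A)$ patch to an invariant finite partition of $M$. As $G^\circ$ is transitive, $R(A)$ is transitive on $A$ for every cone $A$. By induction on $n$, the group is transitive on increasing $n$-tuples, and $M$ is a reduct of $(\Q,<)$. It remains to identify $G$ in the other cases.

\begin{prop}\label{prop:datum}
If $V$ is not linear, then $G=K(\D)$ for a tree datum $\D$ with $F$ profinite.
\end{prop}
\begin{proof}
\emph{Frames.} It is enough to frame the arcs with inner ends, since those inside a given arc are directed under inclusion. For such an arc $s$, let $E(s)$ be the disjoint union, over its allowed orientations, of $c(A)$, where $A$ is the cone into which $s$ starts. Lemma~\ref{lem:colours} gives compatible bijections $\iota:E(s')\to E(s)$ for $s'\subseteq s$.

Fix an oriented arc $s_0$, with pair of ends $e_0$. A frame of $s$ is a bijection $E(s_0)\to E(s)$ of the form $\iota\circ g$, where $g\in G$ and $gs_0\subseteq s$. It orients $s$ in the same way as $gs_0$. Let $F$ be the set of frames of $s_0$. This is a subsemigroup of the compact group of permutations of $E(s_0)$ that preserve the length of tuples. The image $F_1$ of $G_{e_0}$ in $F$ is compact, as $G_{e_0}^\circ$ acts trivially. Since $G_{e_0}$ has finitely many orbits on pairs of vertices, $F$ is a finite union of double cosets of $F_1$. So $F$ is compact, hence a group, and $F_1$ is open in $F$.

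By Lemma~\ref{lem:dense}, $s$ has a frame and can itself be mapped into $s_0$. It follows that its frames form an $F$-torsor. We have obtained a $G$-invariant framing, with $\sgn$ recording orientation. If $e$ is a finite tuple extending $e_0$, the image of $G_e$ has finite index in $F_1$, because $G_{e_0}^\circ$ has finitely many orbits on each sort. So for any arc $s$, the stabiliser of its ends and of any finite tuple has finitely many orbits on $P(s)$.

\emph{The datum.} Choose representatives $v_0\in M$ and $v_1,\ldots,v_r$ of the $G$-orbits on $V$. Let $\Sigma_i$ be the star of $v_i$ and $H_i$ the group induced on it by $G_{v_i}$. The charts are the maps induced by $G$. By (T1) and the previous paragraph, this is a tree datum.

Let $p$ be a frame of an arc $s_1$ with inner ends, and $\varphi$ a frame of an arc $s$. Map $s_1$ into $s_0$, map $s_0$ into the interior of $s$, and insert between these maps one that induces a suitable member of $F$. We get $g\in G$ taking $s_1$ into the interior of $s$ and $p$ to $\varphi$. Choosing for $s_1$ an arc through $v_i$, or pointing towards $v_i$ if it is a leaf, proves (G1) and (G2). So $V$ is the generic $\D$-tree, and $G\leq K(\D)$.

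\emph{Equality.} The group $R(A)$ fixes the frames of the cone $A$. It acts trivially on $c(A)$ by definition. In the unrooted case, a cone facing $A$ contains a cone disjoint from $A$, so Lemma~\ref{lem:colours} deals with the other half of $E(s)$.

\medskip
\underline{Claim}: Let $k$ be an automorphism of the $\D$-tree fixing a cone $A$ and its frames. On any finite set $S\subseteq A$, the map $k$ agrees with an element of $R(A)$.

\emph{Proof}: We may assume that $S$ is closed under meets towards the base $u$ of $A$, and we use induction on $|S|$. Let $w$ be the vertex of $S$ closest to $u$. Let $A_1,\ldots,A_m$ be the cones at $w$ that meet $S$. Since $k$ preserves charts, some $h\in G$ agrees with $k$ on $w$ and its star. Choose $u'$ strictly between $u$ and $w$, so close to $w$ that $hu'$ lies between $u$ and $kw$. Let $B$ be the cone at $u'$ containing $w$.

The map $k$ fixes the frames of $A$, and $h$ acts like $k$ on the frames at $w$. Therefore the map
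\[c(A)\cong c(B)\xrightarrow{\ h\ }c(hB)\cong c(A)\]
is the identity. So some $g\in R(A)$ agrees with $h$ on any prescribed finite subset of $B\cap M$. Either $w\in M$, or $w$ is the median of $u$ and two points of $B\cap M$. We may thus arrange that $g$ agrees with $h$ on $w,A_1,\ldots,A_m$. Now $g^{-1}k$ fixes each $A_j$ and, by transport from $u$, its frames. By induction it agrees on $S\cap A_j$ with some $g_j\in R(A_j)$. Then $gg_1\cdots g_m$ is as required, and the claim is proved.

\medskip
Any finite set lies in a cone $A$. Any automorphism of the $\D$-tree agrees with an element of $G$ on the star of the base of $A$. By the claim, $G$ is dense in $K(\D)$, and $G$ is closed.
\end{proof}

\section{Conclusions}

Let $\D$ be any tree datum, and $M$ the set of vertices of type $0$. For a cone $A$, let $K_A$ be the group of automorphisms which are the identity outside $A$ and on the star of its base.

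\begin{prop}\label{prop:count}
For $K=K(\D)$ and $T$ as in \eqref{eq:T}, we have $\lim f_n^{1/n}=\sup t_n^{1/n}$. This is finite if and only if all local groups have at most exponential growth.

The group $K$ is primitive if and only if the orbits of the groups $K_A$ on $A\cap M$ together connect $M$. This holds in particular when $H_0$ is transitive on incoming frames.
\end{prop}
\begin{proof}
Fix an outgoing frame of a cone $A$. Given a finite nonempty $S\subseteq A\cap M$, transport the frame to the meet $w$ of $S$ towards the base. This determines a local group $L$, and a frame for each cone at $w$ not containing the base. By Lemma~\ref{lem:generic}, the $K_A$-orbit of $S$ is described by $L$, by whether $w\in S$, and by the $L$-orbit of the family of orbits of the parts of $S$ in those cones. By genericity, every such description occurs. This is equation~\eqref{eq:T}, so $K_A$ has $t_n$ orbits on $n$-sets. The description is unchanged when $A$ is replaced by a subcone containing $S$, with the transported frame.

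Every finite set lies in a cone, and there are finitely many orbits of framed cones. So $f_n=O(t_n)$. Conversely, fix $n$. Let $c$ consist of points determining $A$, a point $x\in A\cap M$, and a representative of each $K_A$-orbit on $n$-sets. As $K_A$ is normal in the stabiliser of $A$, the stabiliser of $c$ preserves each of these orbits. Choose $m$ cones branching off at distinct vertices between the base of $A$ and $x$, and place in each an $n$-set from a prescribed orbit. This gives $t_n^m$ sets which are pairwise non-conjugate over $c$. By Lemma~\ref{lem:words}, $t_n^{1/n}\leq\gamma(K)$, and the formula for the limit follows.

For $n\geq2$ we have $t_n\geq f_n(L)$ for each local group $L$. If all $f_n(L)$ are at most $C^n$, then $W_L(T)$ is dominated coefficientwise by $\sum_j(CT)^j$. So $T$ is dominated by an algebraic series and has positive radius of convergence.

Let $\sim$ be a congruence other than equality, and take distinct $x\sim y$. After exchanging them if necessary, some cone $A$ contains $y$ and not $x$. Then $K_Ay$ lies in one class. By transitivity, every point $y$ has such a cone, which we may shrink. Now let $y,z$ lie in the same $K_{A'}$-orbit for some cone $A'$, and take $A\subseteq A'$. By the description above, $K_{A'}$ moves both points into $K_Ay$, so $y\sim z$. Thus every congruence other than equality contains the congruence generated by the orbits of the groups $K_A$, which proves the criterion. If $H_0$ is transitive on incoming frames, then $t_1=1$ and the criterion holds.
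\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Fact~\ref{fact:stable} we may assume that $M$ is unstable, so it contains a line by Theorem~\ref{th:line}. If all its fibres are finite, use Proposition~\ref{prop:circle}. Otherwise Proposition~\ref{prop:pointlike} applies, and either we are in the linear case or Proposition~\ref{prop:datum} gives $G=K(\D)$. The growth constants and the converse come from Section~\ref{sec:groups} and Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:spectrum}]
(1) Consider a tree datum, and let $x>0$ be a point where $T$ converges. Some local group has degree at least $2$. Each orbit of a local group on ordered pairs of distinct points contributes at least $T^2/2$ to \eqref{eq:T}.
\begin{itemize}
\item If there are at least two such orbits in total, then $T\geq x+T^2$.
\item If $|\LL_0|\geq2$, then $T\geq 2x+T^2/2$.
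\item If some $L\in\LL_0$ has nonempty domain, then $T\geq x+xT+(T^2+x^2)/2$.
\end{itemize}
In each case the discriminant gives $x\leq1/4$. So if $\gamma<4$, then $\Sigma_0$ is a leaf, $|\LL_0|=1$, and there is just one other local group $L$, which is $2$-transitive. The equation is $T=x+W_L^{\geq2}(T)$, so $\gamma=\gamma_L$. Conversely, the rooted datum with $F=1$, a leaf, and one star carrying $L$ gives a primitive group with this constant.

(2) Let $L\neq\Sym(m)$ be $2$-transitive of degree at least $m$, where $m$ is finite. We show that $\gamma_L>\gamma_m$. Let $T$ and $T'$ be the series for $\Sym(m)$ and $L$, with radii $\rho$ and $\rho'$. Clearly $\rho'\leq\rho<1$, and we may assume $\rho'>0$. Write the equation for $T$ as $T(x)=\Phi(x,T(x))$. Here $\Phi$ is a polynomial in its second variable, with nonnegative coefficients involving only $x,T(x^2),\ldots,T(x^m)$.

Since $T'\geq T'^2/2$, the number $y=T'(\rho')$ is finite. We have $y>\Phi(\rho',y)$, because $L$ has larger degree or has more orbits on injective $m$-tuples. By continuity, $y>\Phi(x,y)$ for some $x>\rho'$. Iterating $\Phi(x,\cdot)$ from $0$ gives $T(x)\leq y$. Hence $\rho>\rho'$.

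In particular $(\gamma_m)$ is strictly increasing. Its limit is $\gamma_\infty$, since $t_n$ is independent of $m$ for $m\geq n$ and $\gamma=\sup t_n^{1/n}$.

Now let $G$ be a tree group with $\gamma(G)\leq c<\gamma_\infty$, and take the datum of Proposition~\ref{prop:datum}. The degree $m$ of $L$ is bounded in terms of $c$. By the proof of that proposition, $R(A)$ and $K_A$ have the same orbits on tuples. The orbit of a tuple is determined by the rooted tree it spans and by an $L$-orbit at each vertex, hence by the orbits of its subtuples of length at most $\max(m,3)$. The group $F$ acts faithfully on $E(s_0)$ and commutes with taking subtuples. So $|F|$ is bounded in terms of $m$. As there are two stars, each with at most $m+1$ branches, only finitely many data are possible.

(3) If $L=\Sym(m)$, the orbit of a tuple is determined by the rooted tree it spans, so $\sgn$ is injective. The group $H_1$ is transitive on incoming frames with stabiliser $\Sym(m)$, so it is the full automorphism group of its star. This leaves exactly the $C$- and the $D$-relation. The only $2$-transitive groups of degree at most $3$ are symmetric, and by (2) every other $L\neq\Sym(4)$ has $\gamma_L>\gamma_4$.

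It remains to check that $\gamma_3>3$. Otherwise, $y=T(1/3)$ is finite. Using $T(1/9)\geq1/9$, we get
\[y\geq \frac13+\frac{y^2}2+\frac{y^3}6+\frac{1+y}{18}.\]
But $\frac{17}{18}y-\frac12y^2-\frac16y^3<0.36<\frac7{18}$ for all $y\geq0$.
\end{proof}

\section{Producing a line}\label{sec:line}

We now prove Theorem~\ref{th:line}, working in a monster model $\mathfrak U$. By Fact~\ref{fact:order}, there is an indiscernible sequence of elements which some formula divides into two infinite parts. By NIP it is not totally indiscernible. A \emph{sequence} will mean an indiscernible sequence of order type $\Q$ with this Ehrenfeucht--Mostowski type.

\subsection{Positions}

An element $x$ \emph{breaks} a sequence if that sequence is not indiscernible over $x$. Fact~\ref{fact:BL} gives:
\begin{enumerate}[(P1)]
\item an element breaks at most one of two disjoint open intervals of a sequence;
\item an open interval broken by no element of $B$ is indiscernible over $B$ together with the rest of the sequence.
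\end{enumerate}
Also, each term $a$ of a sequence $I$ breaks $I\setminus\{a\}$. Otherwise the type of an increasing tuple would be invariant under adjacent transpositions.

\begin{lemma}\label{lem:pos}
If $x$ breaks $I$, there is a unique real number $\pos_I(x)$ such that $x$ breaks a subsequence of type $\Q$ if and only if that subsequence has terms strictly on both sides of $\pos_I(x)$.
\end{lemma}
\begin{proof}
If $x$ breaks neither of two overlapping open intervals, then by (P2) it does not break their union. By compactness of real intervals, $x$ breaks an open interval exactly when it contains a real number all of whose neighbourhoods are broken. By (P1) there is just one such number $\xi$. The two sides of $\xi$ are mutually indiscernible over $x$.

Suppose that a subsequence with terms on both sides is unbroken. Then $\xi$ indexes a term $a$, and $I'=I\setminus\{a\}$ is indiscernible over $x$. We rule this out by the argument for distality in \cite{SimD}. An automorphism fixing $x$ and preserving $I'$ sends $a$ to some $a'$ filling a different cut of $I'$. Take disjoint open intervals $J\ni a$ of $I'\cup\{a\}$ and $J'\ni a'$ of $I'\cup\{a'\}$. As $a'$ breaks $J'\setminus\{a'\}$, it does not break $J$, by (P1). Symmetrically, $a$ does not break $J'$. By (P2), $J$ and $J'$ are mutually indiscernible. But $x$ breaks both, which contradicts dp-minimality.
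\end{proof}

Fix a sequence $I_-+I_+$ whose two parts have type $\Q$, and write $I_\pm$ for their union. Let $D$ be the set of elements that break $I_-+I_+$ but neither part. A \emph{filling} is a sequence $J$ such that $I_-+J+I_+$ is a sequence; write $\pos_J$ for positions in the latter. By Lemma~\ref{lem:pos}, $D$ consists of the elements with position in $[\inf J,\sup J]$. In particular $J\subseteq D$. For $x,y\in D$, put $x<y$ if $\pos_J(x)<\pos_J(y)$ for some filling $J$. After shrinking $J$, the two positions are $\inf J$ and $\sup J$, and we then say that $J$ \emph{lies between} $x$ and $y$.

\begin{lemma}\label{lem:order}
The relation $<$ is the strict part of a linear quasi-order on $D$, with dense quotient and no endpoints. For each finite $S\subseteq D$ there is a filling $J$ such that the positions of $S$ are interior to $J$ and induce the order on $S$.
\end{lemma}
\begin{proof}
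If $x<y$, then every $z\in D$ satisfies $x<z$ or $z<y$. So for the quasi-order it suffices to prove asymmetry.

Suppose that $J$ lies between $x$ and $y$, and $J'$ between $y$ and $x$. Pick $a\in J'$. Assume first that $\pos_J(a)<\sup J$, and shrink $J$ to its part above that position. By (P2), $J+I_+$ is indiscernible over $I_-a$, so $I_-+a+J+I_+$ is a sequence. The position of $y$ in it is $\sup J$. Hence $I_-+a$ is indiscernible over $yI_+$. By the choice of $J'$, also $a+I_+$ is indiscernible over $yI_-$. Thus, in an increasing tuple from $I_-+I_+$, the last entry from $I_-$ can be moved to $a$ and then into $I_+$ without changing the type over $y$. This contradicts $y\in D$. If $\pos_J(a)=\sup J$, the mirror argument applies with $x$ in place of $y$.

Let $x_1<\cdots<x_m$ represent the classes of $S$. Choose fillings $J_i$ between $x_i$ and $x_{i+1}$. Choose $J_0$ by extending $I_-$ indiscernibly over $x_1I_+$, and $J_m$ symmetrically. For $i<j$, every $a\in J_i$ satisfies $a<x_j$, so it does not break $J_j+I_+$. By (P2) and induction, $J_0+\cdots+J_m$ is a filling. By Lemma~\ref{lem:pos}, the position of $x_i$ in it is the cut between $J_{i-1}$ and $J_i$. This also gives density and the absence of endpoints.
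\end{proof}

\subsection{Definability}

For $x<y$ in $D\cup\{\pm\infty\}$, put $D(x,y)=\{z\in D:x<z<y\}$.

\begin{lemma}\label{lem:slide}
Let $B$ be a small set disjoint from $D(x,y)$, let $Z\subseteq D(x,y)$ be finite, and let $x\leq x'<y'\leq y$. Some automorphism fixing $\acl(BI_\pm xy)$ pointwise maps $Z$ into $D(x',y')$.
\end{lemma}
\begin{proof}
Take a filling $J$ as in Lemma~\ref{lem:order} for $Z,x,x',y',y$, and let $J_0$ be its part strictly between $x$ and $y$. An element breaking $J_0$ lies in $D(x,y)$. So $J_0$ is indiscernible over $BI_\pm xy$, hence over its algebraic closure. Choose terms $a<Z<b$ of $J_0$, and an order automorphism of $J_0$ sending both into $D(x',y')$. An extension to $\mathfrak U$ fixing that algebraic closure preserves $D$ and $<$, and is as required.
\end{proof}

\begin{lemma}\label{lem:finite}
For each $n$, the $n$-tuples from $D(x,y)$ realise finitely many types over its complement.
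\end{lemma}
\begin{proof}
Let $Z_1,\ldots,Z_k$ be $n$-subsets of $D(x,y)$, pairwise non-conjugate over a finite set $B$ disjoint from $D(x,y)$. It suffices to show that $k\leq\gamma(G)^n$.

Let $P\subseteq D$ be the set of realisations of the finitely many types over $I_\pm$ of their elements. On $P$, the relation $z<z'$ is type-definable over $I_\pm$: it says that some filling $J$ has $J+I_+$ indiscernible over $z$ and $I_-+J$ indiscernible over $z'$. It is disjoint from its converse. By compactness, there is an asymmetric relation $\theta$, definable over a finite $c\subseteq I_\pm$, which contains $<$ on $P$.

Take $m$ successive disjoint intervals in $D(x,y)$. By Lemma~\ref{lem:slide}, we can place in each a conjugate over $BI_\pm$ of whichever $Z_i$ we choose. The blocks are recovered from their union: the first is the only $n$-subset all of whose elements are $\theta$-related to all the remaining ones, and so on. We obtain $k^m$ sets of size $nm$, pairwise non-conjugate over $Bc$. Lemma~\ref{lem:words} concludes the proof.
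\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:line}]
The set $D$ is disjoint from $I_\pm$ and invariant over it. By Lemma~\ref{lem:finite}, $D^2$ is a finite union of complete types over $I_\pm$. So $D$ is type-definable and $<$ is relatively definable on it.

Let $x<y$ lie in $D$, and take a filling $J$ with both positions in its interior. The type-definable set $D(x,y)$ is contained in the set of elements breaking $J$. The latter is a union of definable sets and is contained in $D$. By compactness some definable set lies between $D(x,y)$ and $D$. Hence $D(x,y)$ is definable, with its order.

Fix $x_0<y_0$ in $D$ and put $X=D(x_0,y_0)$. Conditions (L1) and (L3) follow from Lemmas~\ref{lem:finite} and~\ref{lem:slide}.

For (L2), let $x<y$ lie in $X$, and take a filling $J$ as in Lemma~\ref{lem:order} for $x_0,x,y,y_0$. By invariance, $D(x,y)$ and its order are definable over $x$, $y$ and increasing tuples $c_-\subseteq I_-$, $c_+\subseteq I_+$. Any other increasing tuples from $I_-$ and $I_+$ define the same objects by the same formulas. Indeed, order automorphisms of $I_-$ and $I_+$ extend to automorphisms fixing $x$ and $y$, and these preserve $D$ and $<$. The sequences $I_-+J_{<x}$ and $J_{>y}+I_+$ are mutually indiscernible over $xy$. So we may also take $c_-$ from the part of $J$ between $x_0$ and $x$, and $c_+$ from the part between $y$ and $y_0$. This is (L2).

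By $\omega$-categoricity, the three conditions depend only on the type of the finite tuple defining $X$ and its order. Realising that type in $M$ gives a line in $M$.
\end{proof}

\end{document}
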